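\documentclass[11pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\calB}{\mathcal B}
\newcommand{\calC}{\mathcal C}
\newcommand{\calF}{\mathcal F}
\newcommand{\calH}{\mathcal H}
\newcommand{\calI}{\mathcal I}
\newcommand{\calK}{\mathcal K}
\newcommand{\calM}{\mathcal M}
\newcommand{\calT}{\mathcal T}
\newcommand{\calV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\del}{\partial}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
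\numberwithin{equation}{section}

\begin{document}

\title{Minimal Hypersurfaces with Prescribed Branching Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct branched minimal hypersurfaces in Euclidean space, as graphs of two-valued functions, without using symmetry. Coloring the region between the two sheets makes the area a convex functional, and the branching set appears as a free boundary of the minimizer.

There are three applications. We solve the Dirichlet problem over any smooth bounded mean convex domain, for arbitrary continuous two-valued data. We show that every homogeneous $\calC^{1,\mu}$ two-valued harmonic function on $\R^3$ of degree greater than one is a blow-up of a two-valued minimal graph, and prove the same in all dimensions under a colorability condition. Finally, a finite graph in the three-ball is isotopic to the branching set of a two-valued minimal graph if and only if all its valences are even. In every dimension, each closed orientable submanifold of codimension two in the ball is a branching set after a $\calC^1$-small perturbation.
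\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
Near a branch point of multiplicity two, a minimal hypersurface is the graph of a two-valued function which does not split into two smooth functions. The picture to keep in mind is $\pm\re(x_1+ix_2)^{3/2}$. By work of Simon--Wickramasekera \cite{SW16} and Krummel--Wickramasekera \cite{KW21}, such a function is $\calC^{1,1/2}$, its branching set is countably $(n-2)$-rectifiable, and its blow-ups at branch points are homogeneous two-valued harmonic functions. Much less is known about which sets and which blow-ups occur.

The difficulty is that the difference of the sheets and its gradient both vanish on the branching set, so this set cannot be chosen freely. Existing constructions locate it by symmetry. It is a linear subspace in \cite{SW07,Kru19}, and it lies in a hyperplane for the graphs coming from the thin obstacle problem \cite{FoS}. Franceschini--Mazzeo--Minter \cite{FMM}, building on Taubes--Wu \cite{TW20}, obtained stratified branching sets: cones over the skeleta of certain tilings of the sphere, for data which are odd under the reflections of the tiling. They left open the construction of less linear branching sets.

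More is known for two-valued \emph{harmonic} functions and $1$-forms, provided one may choose the ambient metric. Chen--He--Salm \cite{CHSa} then realize every compact codimension two submanifold with trivial normal bundle, and Chen--He \cite{CH26} realize some embedding of every finite graph with even valences.

Here we keep the Euclidean metric, solve the minimal surface equation, and assume no symmetry.

\subsection{Main results}
We give three constructions. The first concerns the Dirichlet problem. Take any continuous two-valued function on the boundary of a smooth bounded mean convex domain, and color, with finitely many colors, the components of the set where its values differ. Theorem~\ref{thm:dirichlet} says that there is exactly one two-valued minimal graph with these boundary values to which the coloring extends so that it changes wherever the sheets cross. This graph is stable. The result removes from the large data theorem of \cite[Section 3]{FMM} the symmetry, the average-free condition, the regularity of the data and the restriction to the ball.

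The second construction prescribes the blow-up. Theorem~\ref{thm:tangent} says that every average-free homogeneous $\calC^{1,\mu}$ two-valued harmonic function on $\R^3$ of degree $\nu>1$ is the leading term of a two-valued minimal graph. No non-degeneracy is needed, along the branching rays or at the origin. Together with \cite{SW16}, this identifies all blow-ups, and hence all frequency values, of two-valued minimal graphs in $\R^4$. For $n\geq4$ we prove the same for functions which can be colored, for instance those in which no nodal domain is adjacent to itself.

The third construction prescribes the branching set. By Theorem~\ref{thm:sets}, a finite graph in $B^3$, knotted or not, is isotopic to the \emph{entire} branching set of a two-valued minimal graph over $B^3$ exactly when all its valences are even. For every $n\geq3$, each closed orientable $(n-2)$-dimensional submanifold of $B^n$ occurs, up to a $\calC^1$-small perturbation. This answers the question raised in \cite{FMM}. The same proof gives versions of the results of \cite{CHSa,CH26} quoted above for the flat metric on a ball.

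\subsection{Comments}
A colored two-valued function is a map into the product of a line and a tree. For the Dirichlet energy, maps into trees are familiar from \cite{GS} and from segregation problems \cite{CTV,CL}, and we borrow several ideas from there. Lemma~\ref{lem:flat} is a form of the clean-up lemma of \cite{CKL}, and Proposition~\ref{prop:triple} is close to results of \cite{OV,KW21}. For the area, the regularity in Theorem~\ref{thm:reg} could also be deduced from \cite{Hie}; we give a direct proof with the uniform estimates needed later. The elimination of slowly decaying modes in Section~\ref{sec:perturbative} plays the role of the projection in \cite{CHS}, and is done by a degree argument of Wa\.zewski type. The combination of Runge approximation with a stability theorem follows the strategy of Enciso--Peralta-Salas \cite{EP} for level sets.

Some restrictions in our statements are necessary. Mean convexity is needed already for single-valued graphs \cite{JS}. A branching set of frequency $3/2$ is analytic \cite{KW21}, so a smooth submanifold can in general be realized in this way only after a perturbation. The ball $B^3$ cannot be replaced by $\R^3$, by Hiesmayr's Bernstein theorem \cite{Hie}. On the other hand, we have not been able to remove colorability from Theorem~\ref{thm:tangent} when $n\geq4$, although we know of no function for which it fails. We treat only codimension one and multiplicity two.

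\section{Colored maps}\label{sec:colored}

\subsection{Two-valued functions}
We write a two-valued function as $u=\{u^+,u^-\}$ with $u^-\leq u^+$. It is \emph{average-free} if $u^-=-u^+$, and we then put $|u|=u^+$. The classes $\calC^{1,\mu}$ are those of \cite{SW16}. Let $\calK_u$ be the set where the two values and the two gradients agree. The \emph{branching set} $\calB_u\subset\calK_u$ consists of the points near which $u$ is not a pair of $\calC^1$ functions. The set $\{u^+=u^-\}\setminus\calK_u$, where the sheets cross transversally, is the \emph{wall}.

Let $u\in\calC^{1,\mu}_\loc$ for some $\mu>0$. We call $u$ \emph{minimal} if its graph, counted with multiplicity, is a stationary varifold, and \emph{harmonic} if it is locally a pair of harmonic functions off $\calB_u$.

\begin{prop}[\cite{SW16,KW13,KW21}]\label{prop:known}
Let $u$ be minimal or harmonic on a connected open subset of $\R^n$, with $u^+\not\equiv u^-$. Then $u\in\calC^{1,1/2}_\loc$, $\dim\calK_u\leq n-2$, and $\calB_u$ is countably $(n-2)$-rectifiable. Off $\calB_u$, $u$ is locally a pair of analytic solutions.
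\end{prop}

Since $\calK_u\setminus\calB_u$ is locally an analytic set, $\calK_u$ has $\sigma$-finite $\calH^{n-2}$ measure. Every closed set with this property has zero capacity. We call such a set \emph{negligible}: there are Lipschitz functions $0\leq\chi_j\leq1$ which vanish near it and tend to $1$ in $W^{1,2}_\loc$.

\subsection{Setup}
Fix $k\geq2$. A \emph{coloring} of a continuous two-valued function $u$ is a locally constant map from $\{u^+>u^-\}$ to $\{1,\dots,k\}$. It is \emph{proper} if the two sides of the wall have different colors at each of its points. Consider the tree with $k$ legs,
\[
\mathbf T=\{v\in[0,\infty)^k: v_iv_j=0\text{ for }i\neq j\},\qquad d(v,v')=\sum_i|v_i-v_i'|.
\]
Put $|v|=\sum v_i$ and $s_i=2v_i-|v|$, so that $|s_i|=|v|$. Let $L_{ij}$ be the union of the legs $i\neq j$. On $L_{ij}$ the function $s_i=-s_j$ is an isometry onto $\R$. Checking cases gives
\begin{align}
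d(v,v')&=\max_i\,\big(s_i(v')-s_i(v)\big),\label{eq:d1}\\
d(v,v')&=\max\{f-s_1(v),\,-f-s_2(v)\}\quad\text{if }v'\in L_{12},\ f=s_1(v').\label{eq:d2}
\end{align}
A colored continuous function is the same as a continuous map $U=(h,v)$ into $\R\times\mathbf T$. Here $u^\pm=h\pm|v|$, and the color is the leg containing $v$. We measure distances by $D(U,U')=|h-h'|+d(v,v')$.

Let $F$ be smooth on $\R^n$ with $\Lambda^{-1}I\leq D^2F\leq\Lambda I$, and put $\calM f=\dv DF(\nabla f)$. For $U\in W^{1,2}(\Omega;\R\times\mathbf T)$ and any $i$,
\begin{equation}\label{eq:energy}
\calF(U):=\int_\Omega F(\nabla u^+)+F(\nabla u^-)=\int_\Omega F(\nabla(h+s_i))+F(\nabla(h-s_i)).
\end{equation}
For every $R$ there is a radial $F$ of this kind which equals $\sqrt{1+|p|^2}$ for $|p|\leq R$. We call it an \emph{$R$-truncation} of the area.

In Sections~\ref{sec:perturbative} and~\ref{sec:sets} the colors will be permuted along loops. A \emph{palette} is a $k$-sheeted covering of $\Omega\setminus P$, where $P$ is closed with $\calH^{n-2}(P)$ locally finite. Then $v$ is a section of the associated bundle of trees, with $|v|\in W^{1,2}(\Omega\setminus P)=W^{1,2}(\Omega)$. The quantities $u^\pm$, $d$, $D$ and $\calF$ remain well defined.

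We say that $U,U'$ have the same boundary values if $D(U,U')\in W^{1,2}_0(\Omega)$. A \emph{minimizer} is a map with least $\calF$ for its boundary values. On a bounded domain a minimizer exists for any boundary values, by the direct method. Indeed, $|\nabla v|=|\nabla|v||$ almost everywhere, the constraint $v\in\mathbf T$ passes to almost everywhere limits, and $\calF$ is convex in $u^\pm$.

\begin{lemma}\label{lem:super}
Wherever the palette is trivial, a minimizer satisfies $\calM(h+s_i)\leq0\leq\calM(h-s_i)$ weakly, for every $i$. On an open set where $v\in L_{ij}$, both $h\pm s_i$ are smooth solutions.
\end{lemma}

\begin{proof}
Given a test function $\psi\geq0$, move $v$ a distance $t\psi$ towards the far end of leg $i$. This replaces $s_i$ by $s_i+t\psi$. Replace $h$ by $h\pm t\psi$ and differentiate \eqref{eq:energy} at $t=0^+$. For the last claim use $s_j=-s_i$.
\end{proof}

\subsection{Comparison}
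We shall compare minimizers with each other and with approximate solutions.

\begin{defn}
A colored $W^{1,2}$ map has \emph{defect at most $q$}, where $0\leq q\in L^\infty$, if the following holds near each point outside some negligible set: $v$ lies in a line $L_{ij}$, the functions $h\pm s_i$ are $\calC^2$, and $|\calM(h\pm s_i)|\leq q$.
\end{defn}

\begin{lemma}\label{lem:twopoint}
Let each of $U,U'$ be a minimizer or have defect at most $q$. Put $d=d(v,v')$, $\alpha=h-h'+d$ and $\beta=h-h'-d$. There are measurable symmetric matrices $A,B$, with eigenvalues in $[\Lambda^{-1},\Lambda]$, such that
\begin{equation}\label{eq:twopoint}
\int A\nabla\alpha\cdot\nabla\xi+B\nabla\beta\cdot\nabla\zeta\leq4\int q\,\xi,\qquad \xi=\psi\,\tau(\alpha),\quad\zeta=\psi\,\tau(\beta),
\end{equation}
for every compactly supported Lipschitz $\psi\geq0$ and every non-decreasing Lipschitz $\tau\geq0$.
\end{lemma}

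\begin{proof}
Any two points of $\mathbf T$ lie on a common line. So we can partition $\Omega\setminus P$ into countably many measurable sets, on each of which $v,v'\in L_{ij}$ and $s_i(v)\geq s_i(v')$ for some $i\neq j$. On such a set put $a=h+s_i(v)$ and $b=h-s_i(v)$, and define $a',b'$ likewise. Then $\alpha=a-a'$ and $\beta=b-b'$. Let $A$ be the average of $D^2F$ over the segment $[\nabla a',\nabla a]$, and $B$ its average over $[\nabla b',\nabla b]$.

By truncation we may assume that $\tau$ is bounded. The inequality is linear in $\psi$. Using the cutoffs $\chi_j$ and a partition of unity, we may therefore assume that $\psi$ is supported in a small ball missing $P$ and the negligible sets.

We have $0\leq\xi-\zeta\leq Cd$. For small $t>0$, define $U_t$ by lowering $h$ by $t(\xi+\zeta)/2$ and moving $v$ a distance $t(\xi-\zeta)/2$ towards $v'$. Define $U'_t$ by raising $h'$ and moving $v'$ towards $v$ by the same amounts. These are $W^{1,2}$ maps, and $D(U_t,U)=D(U_t',U')=t\xi$. On each set of the partition, the sheets of $U_t$ are $a-t\xi$ and $b-t\zeta$, and those of $U'_t$ are $a'+t\xi$ and $b'+t\zeta$. Sobolev functions which agree on a set have the same gradient almost everywhere on it. Hence the derivative of $\calF(U_t)+\calF(U'_t)$ at $t=0^+$ is minus the left side of \eqref{eq:twopoint}.

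If $U$ is a minimizer, then $\calF(U_t)\geq\calF(U)$. If it has defect at most $q$, use \eqref{eq:energy} with an index for which $h\pm s_i$ are $\calC^2$ on the ball. Each of these two functions changes by at most $t\xi$. Convexity of $F$ and an integration by parts give $\calF(U_t)\geq\calF(U)-2t\int q\xi$. The same applies to $U'$.
\end{proof}

\begin{corollary}\label{cor:comp}
In the situation of Lemma~\ref{lem:twopoint}:
\begin{enumerate}
\item[(a)] If $q=0$, then $\int\psi^2|\nabla(\alpha-c)_+|^2\leq C\int|\nabla\psi|^2(\alpha-c)_+^2$ for all $c\in\R$.
\item[(b)] Let $q=0$ and $c\geq0$. If $(D(U,U')-c)_+$ has compact support, or $\Omega$ is smooth and it lies in $W^{1,2}_0(\Omega)$, then $D(U,U')\leq c$.
\item[(c)] If $h=h'=0$, then $\dv(A\nabla d)\geq-4q$ weakly in $\Omega$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (a), use $\psi^2$ and $\tau(t)=(t-c)_+$, and note that $\beta\leq\alpha$. For (b), let $\psi\uparrow1$ in (a), using Hardy's inequality in the second case. This gives $\alpha\leq c$. Exchanging $U$ and $U'$ gives $-\beta\leq c$, and $D=\max\{\alpha,-\beta\}$. For (c), take $\tau(t)=\min\{jt_+,1\}$ and let $j\to\infty$.
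\end{proof}

In particular minimizers are unique. If $F$ is even and $h$ has zero boundary values, then $(-h,v)$ is also a minimizer, so $h=0$.

\subsection{Interior regularity}
In this subsection the palette is trivial and constants depend only on $n,k,\Lambda$. Subtracting an affine function from $h$ and rescaling changes $F$ but not $\Lambda$. We use De Giorgi--Nash theory as in \cite[Chapter 8]{GT} and \cite[Chapter 7]{Giu}.

\begin{theorem}\label{thm:reg}
There is $\mu>0$ such that every minimizer on $B_1$ satisfies $\|u\|_{\calC^{1,\mu}(B_{1/2})}\leq C\|u\|_{L^2(B_1)}$. Near each point outside $\calK_u$ at most two colors occur. In particular the coloring is proper.
\end{theorem}

\begin{lemma}\label{lem:flat}
There is $\eps_0>0$ with the following property. Let $U$ be a minimizer on $B_r$. Let $U'=(\ell_0,\ell)$ be an affine map into $\R\times L_{12}$, written in the coordinate $s_1$, with $\nabla\ell\neq0$. If $D(U,U')\leq\eps_0r|\nabla\ell|$ on $B_r$, then $v\in L_{12}$ on $B_{r/2}$.
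\end{lemma}

\begin{proof}
Suppose that $r=1$, that $\frac12\leq|\nabla\ell|\leq2$, and that $D(U,U')\leq\eps$ with $\eps$ small. We find another such map $U''$, with gradient within $C\eps$ of that of $U'$, for which $D(U,U'')\leq\theta\eps/2$ on $B_\theta$. Here $\theta$ is a fixed constant. Iterating this about any $x\in B_{1/2}$ shows that $U(x)$ is a limit of points of $\R\times L_{12}$, which proves the lemma.

Put $w=\sum_{j\geq3}v_j$, $a_1=h+s_1$ and $a_2=h+s_2$. By Lemma~\ref{lem:super}, $a_1$ and $a_2$ are supersolutions, while $a_1+2w=h-s_2$ and $a_2+2w=h-s_1$ are subsolutions. So $w$ is a subsolution of a linear uniformly elliptic equation. Moreover $w\leq\eps$, and $w=0$ where $|\ell|>\eps$. Hence $w\leq C\|w\|_{L^2}\leq C\eps^{3/2}$ on $B_{3/4}$.

Let $\bar a_i$ solve $\calM\bar a_i=0$ in $B_{3/4}$ with the boundary values of $a_i$. By comparison, $\bar a_i\leq a_i\leq\bar a_i+C\eps^{3/2}$. The functions $\bar a_1,\bar a_2$ are within $C\eps$ of $\ell_0+\ell$ and $\ell_0-\ell$. So for some $\mu_0>0$, each $\bar a_i$ is within $C\eps\theta^{1+\mu_0}$ on $B_\theta$ of its first order Taylor polynomial $\ell_i$. Let $U''=\frac12(\ell_1+\ell_2,\ell_1-\ell_2)$. We have
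\[
h=\tfrac12(a_1+a_2)+w,\qquad s_1=\tfrac12(a_1-a_2)-w,\qquad s_2=\tfrac12(a_2-a_1)-w.
\]
By \eqref{eq:d2}, $D(U,U'')\leq C\eps\theta^{1+\mu_0}+C\eps^{3/2}$ on $B_\theta$. Choose first $\theta$ and then $\eps$ small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reg}]
\emph{Step 1: the Lipschitz bound.} Corollary~\ref{cor:comp}(a), applied to the pairs $(U,0)$ and $(0,U)$, bounds $\nabla U$ in $L^2(B_{7/8})$ by $\|u\|_{L^2}$. Now apply it to $U(\cdot+te)$ and $U$, for a unit vector $e$. As $t\downarrow0$, the quotient $\alpha/t$ converges in $L^2_\loc$ to
\[
Q_e=\del_eh+\sum_i|\del_ev_i|=\max\{\del_eu^+,\del_eu^-\}.
\]
So $Q_e$ satisfies the inequality in Corollary~\ref{cor:comp}(a) for all $c$; that is, it lies in a De Giorgi class. It is therefore locally bounded above for every $e$, and $U$ is locally Lipschitz with the required estimate.

\emph{Step 2: an alternative.} Let $H_r(e)=\operatorname{ess\,sup}_{B_r}Q_e$. This is the support function of the convex hull of the essential range of $\nabla u^\pm$ on $B_r$. Its mean $\omega(r)$ over the unit sphere is comparable to the diameter of that hull. We claim that there is $\kappa>0$ such that, for every Lipschitz minimizer on $B_1$, either $\omega(1/4)\leq(1-\kappa)\omega(1)$ or at most two colors occur in $B_{1/4}$.

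Suppose that $U_m$ are counterexamples with $\kappa=1/m$. Normalize so that $\omega(1)=1$, the hull over $B_1$ contains $0$, $h_m(0)=0$ and $DF_m(0)=0$. Each $v_m$ vanishes somewhere. So along a subsequence $U_m\to U$, $H^m_1\to H$ and $DF_m\to DF$, all locally uniformly. The non-negative equi-Lipschitz functions $H^m_1-H^m_{1/4}$ have means tending to zero, so they tend to zero uniformly.

De Giorgi's oscillation lemma states that if $|\{Q_e\leq H_1(e)-t\}\cap B_{1/2}|\geq\sigma$, then $H_{1/4}(e)\leq H_1(e)-c(\sigma)t$ with $c(\sigma)>0$. Hence $Q^m_e\to H(e)$ in measure on $B_{1/2}$.

The supersolutions $a_m=h_m+s_i(v_m)$ converge uniformly to some $a$. Testing with $\psi\,(a-a_m+\|a-a_m\|_\infty)$ and using the monotonicity of $DF_m$ shows that $\nabla a_m\to\nabla a$ in $L^2_\loc$. The same holds for $h_m-s_i(v_m)$. So in the limit $Q_e=H(e)$ almost everywhere in $B_{1/2}$. Thus $\{\nabla u^\pm\}$ is a constant pair $\{p\pm\xi\}$ there, and $\xi\neq0$ because $H$ has mean $1$.

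It follows that $h$ is affine, and that each $s_i$ is a function of $t=\xi\cdot x$ with $|s_i'|=1$. Since $h+s_i$ is a supersolution, $s_i$ is concave. On an interval where $v$ has color $i$, the function $|v|=s_i=-s_j$ is therefore affine, with slope $\pm1$. So $v$ has at most one zero, and by concavity its color changes there. Thus $U$ is an affine map into some $\R\times L_{ij}$. Lemma~\ref{lem:flat} now gives a contradiction for large $m$.

\emph{Step 3: conclusion.} Normalize $\|u\|_{L^2}=1$ and fix $x\in B_{1/2}$. Let $r_x$ be the largest radius $4^{-j}$, $j\geq1$, such that at most two colors occur in $B_{r_x}(x)$; put $r_x=0$ if there is none. By Step 2, the set of values of $\nabla u^\pm$ on $B_r(x)$ has diameter at most $Cr^\mu$ for $r_x\leq r\leq1/4$, with $0<\mu\leq\mu_0$. If $r_x>0$, then $u$ is a pair of solutions in $B_{r_x}(x)$. Their gradients oscillate by at most $Cr_x^\mu$, so they have bounded $\calC^{0,\mu}$ seminorms on $B_{r_x/2}(x)$. If $r_x=0$, then $v(x)=0$ and both $u^\pm$ are differentiable at $x$ with the same gradient, so $x\in\calK_u$. These estimates together prove the theorem.
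\end{proof}

\begin{corollary}\label{cor:stat}
If $F$ is an $R$-truncation of the area and $U$ is a minimizer with $|\nabla u^\pm|\leq R-1$, then $u$ is minimal, and is stable under compactly supported ambient deformations.
\end{corollary}

\begin{proof}
The flow of a compactly supported vector field on $\Omega\times\R$ takes the graphs of $u^\pm$, for a short time, to ordered graphs with slopes less than $R$. It carries the region between them, and so also the coloring. The result is a competitor, whose area is therefore not smaller.
\end{proof}

\section{Branched minimal hypersurfaces with arbitrary boundary data}\label{sec:dirichlet}

In this section the palette is trivial.

\begin{theorem}\label{thm:dirichlet}
Let $n\geq2$, and let $\Omega\subset\R^n$ be a smooth bounded domain whose boundary has non-negative mean curvature. Let $g$ be a continuous two-valued function on $\del\Omega$, with any coloring by $k\geq2$ colors. There is exactly one colored two-valued function $u$ on $\overline\Omega$ such that:
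\begin{enumerate}
\item[(a)] $u\in\calC^0(\overline\Omega)\cap\calC^{1,1/2}_\loc(\Omega)$ is minimal, and its coloring is proper in $\Omega$;
\item[(b)] $u=g$ on $\del\Omega$, with the given colors.
\end{enumerate}
This solution has least area among colored locally Lipschitz functions which agree with it outside a compact set; in particular it is stable. It is average-free if $g$ is. Any two solutions satisfy
\begin{equation}\label{eq:contraction}
\sup_\Omega D(U,U')=\sup_{\del\Omega}D(U,U').
\end{equation}
\end{theorem}

\begin{proof}
Let $u$ satisfy (a), and let $\Omega'\Subset\Omega$ be smooth. By Proposition~\ref{prop:known} and properness, $U$ has defect zero on $\Omega'$ for every $R$-truncation with $R$ large. Corollary~\ref{cor:comp}(b) now gives \eqref{eq:contraction}, and hence uniqueness. It also shows that $U$ is the minimizer on $\Omega'$ for all these truncations, which is the least area property. The average-free statement follows from uniqueness. It remains to prove existence.

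\emph{Step 1: smooth data.} Write the data as $(h_0,v_0)$. Suppose first that $h_0$ and the components of $v_0$ are smooth and that these components have disjoint supports. Such data are uniformly dense: subtract a small constant from each component, take positive parts and mollify.

By Jenkins--Serrin \cite{JS}, the minimal surface equation has solutions $a_i,b_i\in\calC^\infty(\overline\Omega)$ with boundary values $h_0+s_i(v_0)$ and $h_0-s_i(v_0)$. Let $L$ bound their Lipschitz constants. Let $U$ be the minimizer for an $(L+1)$-truncation, with the given data. By Lemma~\ref{lem:super}, $h+s_i\geq a_i$ and $h-s_i\leq b_i$. With \eqref{eq:d1} this yields
\[
D(U(x),U(x_0))\leq L|x-x_0|\qquad\text{for }x\in\Omega,\ x_0\in\del\Omega.
\]
In particular $U$ is continuous on $\overline\Omega$. We now use the Haar--Rad\'o device and compare $U$ with $U(\cdot+e)$ on $\Omega\cap(\Omega-e)$. Corollary~\ref{cor:comp}(b) gives $D(U(x+e),U(x))\leq L|e|$, so $|\nabla u^\pm|\leq L$. By Theorem~\ref{thm:reg}, Corollary~\ref{cor:stat} and Proposition~\ref{prop:known}, $u$ satisfies (a) and (b).

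\emph{Step 2: an interior gradient bound.} We adapt Korevaar's argument \cite{Kor}. Let $u$ be minimal near $\overline B_1$, with $-m\leq u^\pm\leq0$ and $m\geq1$. We bound $\nabla u(0)$ in terms of $n$ and $m$. We may assume that $u^+\not\equiv u^-$, since otherwise the argument needs no cutoff. Over the complement of $\calK_u$ the graph is a smoothly immersed minimal hypersurface $M$. On $M$ put
\[
W=\sqrt{1+|\nabla u|^2},\qquad \phi=1-|x|^2+\frac{x_{n+1}}{2m},\qquad \eta=e^{K\phi}-1,\qquad K=33nm^2.
\]
We have $\Delta_M\phi\geq-2n$. Where $W\geq32m$ we have $|\nabla^M\phi|\geq1/(4m)$, and so $\Delta_M\eta>0$. Since $\Delta_M(1/W)\leq0$,
\[
\dv_M\big(W^{-2}\nabla^M(\eta W)\big)\geq W^{-1}\Delta_M\eta\qquad\text{where }\eta\geq0.
\]
The function $\psi=(\eta W-32me^K)_+$ is bounded and vanishes near $|x|=1$. Where it is positive, $\eta>0$ and $W>32m$. Test with $\chi_j^2\psi$, where $\chi_j$ are the cutoffs for $\calK_u$, to get
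\[
\int_M\chi_j^2\,\psi\,W^{-1}\Delta_M\eta\leq\int_M\psi^2W^{-2}|\nabla^M\chi_j|^2\longrightarrow0.
\]
Hence $\psi=0$. Since $\phi\geq1/2$ over the origin, this is the desired bound.

\emph{Step 3: continuous data.} Approximate the data as in Step 1. By \eqref{eq:contraction}, the solutions $U_j$ converge uniformly on $\overline\Omega$ to some $U$. By Step 2, their gradients are uniformly bounded on each ball $B\Subset\Omega$. Fix a truncation with $R$ larger than this bound plus one, and let $V$ be the minimizer on $B$ with the boundary values of $U$. Corollary~\ref{cor:comp}(b) gives $D(U_j,V)\leq\sup_BD(U_j,U)\to0$. So $U=V$ on $B$, and we conclude as in Step 1.
\end{proof}

\begin{remark}
The proof applies equally on $\Omega\times\mathbb T^N$. The large data solutions of \cite{FMM} are special cases: color a point by its tile and by the sign of a branch of $u$ chosen on that tile.

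Branching is an open condition on the data. Indeed, an unbranched solution over a ball is globally a pair of solutions there, and so is any uniform limit of such. By \eqref{eq:contraction}, all colored data which are uniformly close to those of a branched solution give branched solutions.
\end{remark}

\section{Perturbative examples}\label{sec:perturbative}

From now on all functions are average-free, so $h=0$. Fix a $2$-truncation $F$ of the area. For $0<\eps\leq1$ put $F_\eps(p)=\eps^{-2}(F(\eps p)-1)$, and put $F_0(p)=|p|^2/2$. These integrands share one constant $\Lambda$, and their operators satisfy
\begin{equation}\label{eq:Meps}
|\calM_\eps f-\Delta f|\leq C\eps^2|\nabla f|^2|D^2f|.
\end{equation}
If $v$ is an $F_\eps$-minimizer, then $\eps v$ is an $F$-minimizer.

\subsection{Homogeneous models}
A \emph{model} is a non-zero average-free harmonic two-valued function $\vphi$ on $\R^n$ which is homogeneous of degree $\nu>1$. As in \cite{TW20}, we regard it as a section of a flat real line bundle $\calI$ over $\R^n\setminus\calB_\vphi$. We call $\vphi$ \emph{colorable} if it has a dilation invariant proper coloring, for a dilation invariant palette whose exceptional set $P$ is a cone with $\vphi\neq0$ on $P\setminus\{0\}$. We denote the resulting colored map by $\Phi$.

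\begin{lemma}\label{lem:colorable}
A model is colorable if no component of $\{\vphi\neq0\}$ lies on both sides of the wall at some point. If $n=3$, every model is colorable.
\end{lemma}

\begin{proof}
In the first case give each component its own color. There are finitely many components, by the Faber--Krahn inequality on the sphere.

Let $n=3$. Then $\calK_\vphi$ is a finite union of rays. Otherwise rays would accumulate at one of them. A suitable blow-up at a point of that ray would have the form $\pm\re(cz^{m/2})$ by \cite{SW16}, and yet have a second line of critical zeros, which is impossible. By separation of variables, $\vphi=\re(cz^{m/2})+O(|z|^{m/2+1})$ on $S^2$ near each branch point, with the corresponding expansion for the gradient. Here $c\neq0$ and $m\geq3$ is odd. So the wall cuts a thin conical tube around each branching ray into $m$ sectors. Let $\calT$ be the union of these tubes.

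Inside $\calT$ use three colors, giving adjacent sectors different colors. Outside $\calT$ let the palette consist of the two unit vectors of $\calI$ and one \emph{spare} color. There any section $f$ of $\calI$ is a colored map, with color $f/|f|$. Let $P$ consist of the origin and the midline, on $\del\calT$, of each sector. Each piece of $\del\calT\setminus P$ meets the wall once. Along that piece, identify the colors on the two sides of the wall with the corresponding values of $\vphi/|\vphi|$, and the third color with the spare one. This defines the palette and a proper coloring.
\end{proof}

The main theorem of this section is the following.

\begin{theorem}\label{thm:tangent}
Let $\vphi$ be a colorable model of degree $\nu$ on $\R^n$, for example any model on $\R^3$. There are $\delta>0$ and an average-free minimal two-valued function $u$ on a ball about $0$ such that
\[
|u|=|\vphi|+O(|x|^{\nu+\delta})\qquad\text{as }x\to0.
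\]
If $\calB_\vphi\neq\emptyset$, then $0$ is a branch point of $u$, with frequency $\nu$.
\end{theorem}

\subsection{The linearized problem}
Fix a colorable model, and put $\Gamma=\calK_\vphi\cup P$. This cone is negligible. Let $r=\dist(\cdot,\calK_\vphi)$. Since $\vphi\in\calC^{1,1/2}$, we have $|\nabla\vphi|\leq Cr^{1/2}$ and $|D^2\vphi|\leq Cr^{-1/2}$ on $B_1$. By \eqref{eq:Meps}, $\Phi$ has defect at most $C\eps^2$. So Corollary~\ref{cor:comp}(c) gives, for every $F_\eps$-minimizer $v$ on $B_1$ and $t<1$,
\begin{equation}\label{eq:sup}
\sup_{B_t}d(v,\Phi)\leq C_t\big(\|d(v,\Phi)\|_{L^2(B_1)}+\eps^2\big).
\end{equation}

The Friedrichs Laplacian on sections of $\calI$ over $S^{n-1}\setminus\Gamma$ has discrete spectrum. This follows from the Sobolev inequality for $|\psi|$ and Rellich's theorem away from $\Gamma$. Its eigensections extend to harmonic sections $\Psi_l$, homogeneous of degrees $0\leq\gamma_1\leq\gamma_2\leq\cdots$, which we take orthonormal in $L^2(B_1)$.

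Let $w$ be a harmonic section on $B_1\setminus\Gamma$ which is bounded on each smaller ball. Then $w=\sum c_l\Psi_l$. Indeed, Caccioppoli's inequality with the cutoffs $\chi_j$ gives $\nabla w\in L^2_\loc(B_1)$ and $\chi_jw\to w$ in $W^{1,2}_\loc$. So each Fourier coefficient of $w$ solves the radial Euler equation, and boundedness selects the solution $|x|^{\gamma_l}$.

To a colored map $v$ we attach the section
\[
X(v)=(|v|-|\vphi|)\,\vphi/|\vphi|,
\]
defined almost everywhere. We have $|X(v)|\leq d(v,\Phi)$, with equality where $v$ and $\Phi$ have the same color.

\begin{lemma}\label{lem:lin}
Let $v_m$ be $F_{\eps_m}$-minimizers on $B_1$ with $\|d(v_m,\Phi)\|_{L^2}\leq\eta_m$, where $\eta_m\to0$ and $\eps_m^2/\eta_m\to0$. Along a subsequence, $X(v_m)/\eta_m$ converges weakly in $L^2(B_1)$ and strongly in $L^2_\loc(B_1)$ to $w=\sum c_l\Psi_l$, with $\sum c_l^2\leq1$. Moreover $d(v_m,\Phi)/\eta_m\to|w|$ in $L^2_\loc(B_1)$.
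\end{lemma}

\begin{proof}
By \eqref{eq:sup}, $d(v_m,\Phi)/\eta_m$ is locally bounded. So on compact sets the colors of $v_m$ and $\Phi$ agree outside $\{|\vphi|\leq C\eta_m\}$, whose measure tends to zero.

Near a point outside $\Gamma$, $\Phi$ lies in a line, say $L_{12}$, and $f=s_1(\Phi)$ is harmonic. Put
\[
g_1=\frac{f-s_1(v_m)}{\eta_m},\qquad g_2=\frac{-f-s_2(v_m)}{\eta_m}.
\]
These are bounded, and they equal $-X(v_m)/\eta_m$ and $X(v_m)/\eta_m$ where the colors agree. By Lemma~\ref{lem:super}, $\dv(A_i\nabla g_i)\geq-C\eps_m^2/\eta_m$, where $A_i$ is an average of $D^2F_{\eps_m}$. Caccioppoli's inequality bounds $g_i$ in $W^{1,2}_\loc$, and it follows that $A_i\to I$ in measure. So along a subsequence $g_1,g_2$ converge in $L^2_\loc$ to subharmonic functions $-w,w$. Hence $w$ is harmonic off $\Gamma$. The local bounds give the remaining claims.
\end{proof}

Let $N$ be the number of indices with $\gamma_l\leq\nu$, and let $\Pi f=(\langle f,\Psi_l\rangle_{L^2(B_1)})_{l\leq N}\in\R^N$. Fix $\delta>0$ with
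\[
\nu+2\delta\leq\gamma_{N+1},\qquad\delta\leq2(\nu-1).
\]
The next result removes these $N$ modes. For use in Section~\ref{sec:sets}, we treat finitely many models $\vphi_p$ at once, with a common $\delta$.

\begin{prop}\label{prop:shoot}
There is $b_0>0$, depending only on $\delta$ and the degrees $\nu_p$, such that for each $b\in(0,b_0]$ there is $\eta_0>0$ with the following property. Let $0<\eta\leq\eta_0$ and $\eps^2\leq\eta_0\eta$. For $a\in\prod_p\R^{N_p}$ with $|a|\leq2b$, let $v_{a,p}$ be $F_\eps$-minimizers on $B_1$ which depend continuously on $a$ in $L^2$. Suppose that
\[
\|d(v_{a,p},\Phi_p)\|_{L^2(B_1)}\leq\eta\quad\text{for all }p,\qquad\big|\big(\eta^{-1}\Pi X(v_{a,p})\big)_p-a\big|<b.
\]
Then there is $a$ such that $d(v_{a,p},\Phi_p)\leq C\eta|x|^{\nu_p+\delta}$ on $B_{1/2}$ for all $p$.
\end{prop}

\begin{proof}
We suppress $p$. The map $v^{(j)}(x)=2^{j\nu}v_a(2^{-j}x)$ is an $F_{\eps_j}$-minimizer, with $\eps_j=2^{-j(\nu-1)}\eps$. Put $\eta_j=2^{-j\delta}\eta$, so that $\eps_j^2\leq\eta_0\eta_j$. Let
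\[
y_j(a)=\eta_j^{-1}\Pi X(v^{(j)}),\qquad E_j(a)=\eta_j^{-1}\|d(v^{(j)},\Phi)\|_{L^2(B_1)}.
\]
With several models, $y_j$ is the combined vector and $E_j$ is the maximum. Let $\mathbf M$ be the diagonal matrix with entries $2^{\nu+\delta-\gamma_l}\in[2^\delta,2^{\nu+\delta}]$, $l\leq N$. Given $\sigma>0$, we claim that for small $\eta_0$,
\begin{equation}\label{eq:step}
E_j\leq1\quad\Longrightarrow\quad|y_{j+1}-\mathbf My_j|\leq\sigma\ \text{ and }\ E_{j+1}\leq|y_{j+1}|+2^{-\delta}+\sigma.
\end{equation}
This follows from Lemma~\ref{lem:lin} by contradiction. In the limit, passing from $j$ to $j+1$ multiplies $c_l$ by $2^{\nu+\delta-\gamma_l}$, and this factor is at most $2^{-\delta}$ for $l>N$.

Choose $b_0$ with $\|\mathbf M\|b_0\leq(1-2^{-\delta})/2$, and $\sigma<\min\{(1-2^{-\delta})/4,\,(2^\delta-1)b\}$. Define the open sets
\[
O_j=\{a:|a|<2b,\ |y_i(a)|<b\text{ for }0\leq i\leq j\}.
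\]
By hypothesis $|y_0|>b$ when $|a|=2b$, and $\deg(y_0,O_0,0)=1$. By \eqref{eq:step} and induction, $E_0,\dots,E_{j+1}\leq1$ on $\overline O_j$. If $a\in\overline O_j$ and $|y_i(a)|=b$ with $i\leq j$, then
\[
y_{i+1}\cdot y_i\geq2^\delta b^2-\sigma b>b^2,
\]
so $|y_{i+1}|>b$, which forces $i=j$. Thus on $\del O_j$ we have $|y_j|=b$ and $y_{j+1}\cdot y_j>0$. By homotopy and excision,
\[
\deg(y_{j+1},O_{j+1},0)=\deg(y_{j+1},O_j,0)=\deg(y_j,O_j,0)=1.
\]
The nested compact sets $\overline O_j$ are therefore non-empty and have a common point $a$. There $E_j\leq1$ for all $j$, and \eqref{eq:sup} gives the pointwise bound.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:tangent}}
Smooth sections compactly supported in $S^{n-1}\cap\{\vphi\neq0\}\setminus P$ are dense in $L^2$. So we can choose such sections $\zeta_1,\dots,\zeta_N$ for which the coefficient of $\Psi_{l'}|_{S^{n-1}}$ in $\zeta_l$ is $\delta_{ll'}$, for $l'\leq N$. Extend them to $B_1$ by a radial cutoff.

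Take $\eps=\eta$ small. Let $\Phi_a$ be the map with the colors of $\Phi$ and with $X(\Phi_a)=\eta\,a\cdot\zeta$. It has defect at most $C\eta(|a|+\eta)$. Let $v_a$ be the $F_\eps$-minimizer with the same boundary values. It depends continuously on $a$, by Corollary~\ref{cor:comp}(b). Corollary~\ref{cor:comp}(c) and the global H\"older estimate give, for some $\mu>0$,
\[
d(v_a,\Phi_a)\leq C\eta(|a|+\eta)(1-|x|)^\mu.
\]
If $b$ and $\eta$ are small, it follows that $\|d(v_a,\Phi)\|_{L^2}\leq\eta$ for $|a|\leq2b$. Suppose that $\eta_m\to0$ and $a_m\to a$. Any limit $w$ given by Lemma~\ref{lem:lin} satisfies $|w-a\cdot\zeta|\leq C(1-|x|)^\mu$, and so $\Pi w=a$. Hence $\eta^{-1}\Pi X(v_a)\to a$ uniformly as $\eta\to0$. Proposition~\ref{prop:shoot} now gives a minimizer $v$ with $d(v,\Phi)\leq C\eta|x|^{\nu+\delta}$ on $B_{1/2}$.

On a conical neighborhood of $P$ we have $|\vphi|\geq c|x|^\nu$. So for small $\eta$, $v$ has the color of $\Phi$ there. The function $|v|$ then solves $\calM_\eps|v|=0$ off $P$, and therefore across $P\setminus\{0\}$, since $P$ is negligible. Elsewhere Theorem~\ref{thm:reg} applies on the balls $B_{c|x|}(x)$. We obtain $|\nabla v|\leq C|x|^{\nu-1}$, with the matching scaled H\"older bounds. So $\pm\eps|v|$ is $\calC^{1,\mu}$ near $0$, with small gradient. By Corollary~\ref{cor:stat} its graph is stationary away from the origin, and a single point is removable.

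Finally put $u(x)=\pm\lambda^{-1}\eps|v|(\lambda x)$, where $\eps\lambda^{\nu-1}=1$. The rescalings $t^{-\nu}u(t\,\cdot)$ converge to $\vphi$ in $\calC^1_\loc$ as $t\to0$. So $0\in\calB_u$ if $\vphi$ is branched. \qed

\section{Prescribed branching sets}\label{sec:sets}

\begin{theorem}\label{thm:sets}
Let $B\subset\R^n$ be an open ball, and let $\Sigma\subset B$ be one of the following:
\begin{enumerate}
\item[(a)] a compact orientable smooth submanifold of codimension two without boundary, $n\geq3$;
\item[(b)] a finite piecewise linear graph whose vertices all have positive even valence, $n=3$.
\end{enumerate}
Then there is an average-free minimal two-valued function $u$ on $B$ such that $\calB_u$ is the image of $\Sigma$ under an ambient isotopy, which moves points as little as we please. In case \textup{(a)}, $\calB_u$ is a normal graph over $\Sigma$ with arbitrarily small $\calC^1$ norm. The same holds with ``harmonic'' in place of ``minimal''.

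Conversely, if $n=3$ and the branching set of a minimal or harmonic two-valued function on $B$ is ambient isotopic to a finite piecewise linear graph, then all valences are positive and even.
\end{theorem}

We first describe the local structure along the edges and at the vertices.

\subsection{Triple junctions}
Write $x=(z,y)\in\C\times\R^{n-2}$. Let $Y_0$ be $\pm\re z^{3/2}$ with its three sectors colored $1,2,3$. Let $\mathcal Y$ be the family of positive multiples of compositions of $Y_0$ with rigid motions.

\begin{prop}\label{prop:triple}
There is $\eta_1>0$ with the following property. Let $v$ be an $F_\eps$-minimizer on $B_2$, for the trivial palette with three colors. Suppose that $d(v,Y_0)\leq\eta\leq\eta_1$ and $\eps^2\leq\eta_1\eta$. Then in $\{|z|<\frac14,|y|<\frac14\}$ the branching set of $\pm|v|$ is a graph over the $y$ variables with $\calC^1$ norm at most $C\eta$. Near every other point of this cylinder at most two colors occur.
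\end{prop}

\begin{proof}
We first list the $\Psi_l$ for this model. The norm of a difference quotient of $\Psi_l$ in $y$ is subharmonic and bounded in $L^2_\loc$. So $\del_y\Psi_l$ is a locally bounded harmonic section of degree $\gamma_l-1$. Repeating this shows that $\Psi_l$ is a polynomial in $y$, whose top coefficients are homogeneous harmonic sections in $z$. Hence $\gamma_l\in\{\frac12,\frac32,\frac52,\dots\}$. The modes of degree at most $\frac32$ are spanned by $\re(cz^{1/2})$, $y_j\re(cz^{1/2})$ and $\re(cz^{3/2})$. These are exactly the tangent vectors to $\mathcal Y$ at $Y_0$.

We deduce a decay statement. There is $\theta\in(0,\frac18)$ such that, if $\eta_1$ is small and $\|d(v,Y_0)\|_{L^2(B_1)}\leq\eta$, then some $Y\in\mathcal Y$ with parameters within $C\eta$ of those of $Y_0$ satisfies
\[
\|d(v,Y)\|_{L^2(B_{2\theta})}\leq\tfrac12\eta\,\theta^{2+n/2}.
\]
Indeed, along a sequence of counterexamples apply Lemma~\ref{lem:lin}, and choose $Y_m$ so that $X(Y_m)/\eta_m$ tends to the part of $w$ of degree at most $\frac32$. The colors of $v_m$, $Y_m$ and $Y_0$ agree off sets of vanishing measure. So $d(v_m,Y_m)/\eta_m$ tends in $L^2_\loc$ to the norm of the remaining part of $w$. Its $L^2(B_{2\theta})$ norm is at most $(2\theta)^{5/2+n/2}$, which is a contradiction for small $\theta$.

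Fix $y$ and iterate, starting at $(0,y)$. At each step recenter at the point where the axis of the new $Y$ meets $\C\times\{y\}$, and rescale so that $Y$ becomes $Y_0$. Each step multiplies $\eta$ by $\theta^{1/2}$ and $\eps^2$ by at most $2\theta$, so the hypotheses persist. The changes of parameters are summable. With \eqref{eq:sup} we obtain $Y^y\in\mathcal Y$, within $C\eta$ of $Y_0$, whose axis meets $\C\times\{y\}$ at a point $x(y)$, and
\begin{equation}\label{eq:decay}
d(v,Y^y)\leq C\eta\,|x-x(y)|^2\qquad\text{on }B_{1/2}(x(y)).
\end{equation}
By Theorem~\ref{thm:reg}, the rescalings of $\pm|v|$ about $x(y)$ converge in $\calC^1$ to a branched function. So $x(y)$ is a branch point. Near any other point of the slice, \eqref{eq:decay} and Lemma~\ref{lem:flat} show that at most two colors occur.

Finally, let $r=|x(y)-x(y')|$ be small. By \eqref{eq:decay}, $d(Y^y,Y^{y'})\leq C\eta r^2$ on $B_r(x(y))$. Rescale this ball to unit size. In the finite dimensional family $\mathcal Y$ the uniform distance controls the axis. So $x(y')$ is within $C\eta r^{3/2}$ of the axis of $Y^y$, and the two axes make an angle at most $C\eta r^{1/2}$. Thus $y\mapsto x(y)$ is $\calC^1$, with the stated bound.
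\end{proof}

\subsection{Vertices of every even valence}
Models on $\R^3$ with any even number $2m\geq4$ of branching rays are found in \cite{CH24}. We need the vanishing order along every ray to be exactly $3/2$. The construction below adjusts the length of a slit, in the spirit of \cite{FS25}.

\begin{lemma}\label{lem:vertex}
For each $m\geq2$ there is a model on $\R^3$ whose branching set consists of $2m$ rays, along each of which it vanishes to order exactly $3/2$.
\end{lemma}

\begin{proof}
For $m=2$ take the tetrahedral example of \cite{TW20}. Let $m\geq3$. In Mercator coordinates the metric of $S^2$ is $V(dt^2+d\theta^2)$, with $V=\cosh^{-2}t$. The function $|x|^\nu g(t,\theta)$ is harmonic exactly when $g$ is annihilated by
\[
L=\del_t^2+\del_\theta^2+\nu(\nu+1)V.
\]
For $T>0$, let $g>0$ be the normalized first Dirichlet eigenfunction of the slit lune
\[
S_T=\{|\theta|<\pi/m\}\setminus\{\theta=0,\ |t|\geq T\},
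\]
and let $\nu=\nu(T)\in(m/2,m)$ be its degree. Both depend continuously on $T$, and $\nu\to m$ as $T\to0$. The function $g$ is even in $t$ and in $\theta$, and is $O(e^{-m|t|})$. Being positive, it vanishes to order exactly $1/2$ at the tips of the slits.

Put $\omega(t)=\del_\theta g(t,0^+)$. This vanishes for $|t|<T$ and is positive for $t>T$. It is $O((t-T)^{-1/2})$ near $T$ and $O(e^{-mt})$ at infinity. Let $p$ be the solution of $p''+\nu(\nu+1)Vp=0$ which tends to $1$ as $t\to+\infty$, and put
\[
I(T)=\int_T^\infty\omega p\,dt.
\]
This is continuous in $T$, because $2\omega\,dt$ is the distribution $Lg$ on the slit.

Suppose that $I(T)=0$. Let $c(t)$ be the even function which vanishes on $[-T,T]$ and solves $c''+\nu(\nu+1)Vc=-\omega$. Since $(c'p-cp')'=-\omega p$ and $I(T)=0$, the function $c$ is bounded. On $0<\theta<\pi/m$ define
\[
f(t,\theta)=c(t)+\int_0^\theta g(t,\theta')\,d\theta'.
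\]
Then $Lf=0$. Also $\del_\theta f=0$ on $\{\theta=\pi/m\}$ and on $\{\theta=0,|t|>T\}$, while $f=0$ on $\{\theta=0,|t|\leq T\}$. Extend $f$ to $S^2$ by even reflections. It is bounded, and so smooth at the poles. It solves the equation off the $m$ segments $\{\theta\in2\pi\mathbb Z/m,\ |t|\leq T\}$, and continues across each of them as $-f$. At their $2m$ endpoints $f$ vanishes to order at least $3/2$, and the order is exactly $3/2$ because $\del_\theta f=g$. So $\pm|x|^\nu f$ is the required model.

It remains to find a zero of $I$. For large $T$ we have $p>0$ on $[T,\infty)$, so $I>0$. For $\nu>2$, let $t_*(\nu)$ be the largest zero of $p'$. When $\nu=2$ this zero is $0$, so by Sturm comparison $t_*$ is positive and continuous, and tends to $0$ as $\nu\downarrow2$. Put $t_*=0$ for $\nu\leq2$. The function $T-t_*(\nu(T))$ is negative for small $T$ and positive for large $T$. Let $T>0$ be a zero of it. Then $\nu>2$, $p'(T)=0$, and $p'\geq0$ on $[T,\infty)$. We show that $I(T)\leq0$.

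Let $G=|x|^\nu g$, and let $\mathbf C$ be the cone over $S_T$. Every vertical line meets $\mathbf C$ in an interval symmetric about $x_3=0$. So for $s>0$, the function $G(x',x_3)-G(x',2s-x_3)$ is harmonic in $\mathbf C\cap\{x_3>s\}$ and non-positive on the boundary of this set. It grows at most like $|x|^\nu$, and the first Dirichlet exponent of $\mathbf C\cap\{x_3>0\}$ exceeds $\nu$. By the Phragm\'en--Lindel\"of principle it is non-positive. So $G$ is non-increasing in $x_3>0$.

Since $G=|x'|^\nu g\cosh^\nu t$ and $x_3=|x'|\sinh t$, it follows that $\omega\cosh^\nu t$ is non-increasing on $(T,\infty)$. As $\nu>2$, so is $\omega/V$. Its superlevel sets are thus intervals $(T,t_1)$, and $\int_T^{t_1}p''=p'(t_1)\geq0$. By the layer cake formula,
\[
\nu(\nu+1)I(T)=-\int_T^\infty\frac\omega V\,p''\,dt\leq0.
\]
The intermediate value theorem completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sets}}
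We begin with the converse. The local sheets of $u$ form a double covering of $B\setminus\calB_u$. Suppose that it is trivial around an edge, or around an isolated vertex. Then the two sheets extend there as $\calC^1$ functions, because $\calB_u\subset\calK_u$, and this is a contradiction. So the monodromy around every edge is non-trivial. A small sphere about a vertex then shows that its valence is even.

We turn to existence. Let $\calV$ be the set of vertices of valence at least four; it is empty in case (a). For $p\in\calV$, let $\vphi_p$ be the model of Lemma~\ref{lem:vertex} with the valence of $p$, centered at $p$. After a small isotopy and a dilation, we may assume that $\Sigma\setminus\calV$ is smooth, that the balls $B_8(p)$ are disjoint, and that $\Sigma=\calB_{\vphi_p}$ in $B_8(p)$. Let $\Omega\Subset\Omega'$ be balls containing the closures of $B$ and of all the $B_8(p)$.

Put $r=\dist(\cdot,\Sigma)$. We shall use that, for $0<t<1/2$,
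\begin{equation}\label{eq:potential}
\int_{\{r<t\}}|x-x'|^{2-n}\,dx'\leq Ct^2\log(1/t).
\end{equation}
We choose small parameters $b,s,\rho,\eps$ in this order, and put $\eta=\rho^2$ and $\ell=\log(1/\rho)$. Constants do not depend on these parameters unless a subscript says so. If $\calV$ is empty, take $s=\rho$ and omit everything that refers to $a$, $b$ or the vertices.

\emph{Step 1: a first approximation.} Since $\Sigma$ is a cycle mod $2$, the linking number mod $2$ defines a flat line bundle $\calI$ on $\R^n\setminus\Sigma$ with monodromy $-1$ around each meridian. Use normal coordinates $(z,y)$ along $\Sigma\setminus\calV$. There is a section $\phi_0$ of $\calI$, defined near $\Sigma$ and on the balls $B_6(p)$, which equals $\vphi_p$ on $B_6(p)$ and has the form
\[
\phi_0=\re\big(c(y)z^{3/2}\big)+O(|z|^{5/2}),\qquad c(y)\neq0,
\]
with the corresponding bounds on two derivatives. In case (a), use the framing given by a Seifert hypersurface and take $c=1$. In case (b), $c$ is a section of a complex line bundle over a curve, so it can be extended from the balls without zeros. A direct computation gives $|\Delta\phi_0|\leq Cr^{1/2}$.

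\emph{Step 2: Runge approximation.} Put
\[
\mathcal N=\{r<4\rho\}\cup\bigcup_pB_6(p),\qquad K=\Big(\{r\leq2\rho\}\cup\bigcup_p\overline B_4(p)\Big)\cap\{r\geq\rho\},
\]
and $M=\Omega'\cap\{r>\rho/2\}$. Let $f$ be a smooth section on $\mathcal N\setminus\Sigma$ which is harmonic in the balls $B_6(p)$ and satisfies $|\Delta f|\leq q_0$. We claim that there is a harmonic section $\hat f$ on $M$ with
\begin{equation}\label{eq:runge}
|\hat f-f|+r|\nabla(\hat f-f)|\leq Cq_0\rho^2\ell\qquad\text{on }K.
\end{equation}
Solve $\Delta g=-\mathbf 1_{\mathcal N}\Delta f$ on $M$ with zero boundary values. By Kato's inequality and \eqref{eq:potential}, $|g|\leq Cq_0\rho^2\ell$. Interior estimates give the same bound for $r|\nabla g|$ on $K$. The section $f+g$ is harmonic on $M\cap\mathcal N$.

The Lax--Malgrange theorem \cite[\S3.10]{Nar} states that solutions of an analytic elliptic equation on an open subset of a manifold are locally smooth limits of global solutions, provided the complement of the subset has no compact component. This condition holds for $M\setminus\mathcal N$. Applying the theorem to $f+g$ proves the claim.

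We use \eqref{eq:runge} for $f=\phi_0$, with $q_0=C\rho^{1/2}$. We also use it for $f=f_{p,l}$, $l\leq N_p$, where $f_{p,l}$ is the mode $\Psi_l$ of $\vphi_p$ times a radial cutoff equal to $1$ on $B_6(p)$ and supported in $B_7(p)$. For these $q_0=C$. The eigensections vanish to order at least $1/2$ at the branch points and $\gamma_1>0$, so $|f_{p,l}|+r|\nabla f_{p,l}|\leq Cr^\mu$ for some $\mu>0$. For $|a|\leq2b$, put $w_a=\hat\phi_0+\eta\sum a_{p,l}\hat f_{p,l}$. Then on $K$,
\[
|w_a-\phi_0|+r|\nabla(w_a-\phi_0)|\leq C(\rho^{5/2}\ell+\eta r^\mu).
\]

\emph{Step 3: an approximate solution.} Choose a cutoff $\chi$ with $|\nabla^j\chi|\leq Cr^{-j}$ for $j\leq2$ which equals $1$ on the first of the following sets and is supported in the second:
\[
\{r\leq\rho\}\cup\{r\leq s,\ \dist(\cdot,\calV)\leq2\},\qquad\{r\leq2\rho\}\cup\{r\leq2s,\ \dist(\cdot,\calV)\leq4\}.
\]
The section $\phi_a=\chi\phi_0+(1-\chi)w_a$ is defined on $\Omega'\setminus\Sigma$, and
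\begin{equation}\label{eq:defect}
|\Delta\phi_a|\leq C\rho^{1/2}\mathbf 1_{\{r\leq2\rho\}}+C(\rho^{5/2}\ell+\eta r^\mu)\,r^{-2}\,\mathbf 1_{\{\rho\leq r\leq2s\}}.
\end{equation}

Let $\calT$ be the tube $\{|z|<t(y)\}$. Here $t(y)=s|y-p|/4$ for $|y-p|\leq1$, $t(y)=\rho/4$ outside the balls $B_{3/2}(p)$, and $t$ is affine in between. Then $\phi_a=\phi_0$ on $\{|z|\leq2t\}$. The three sectors of $\phi_0$ form a three-sheeted covering of $\Sigma\setminus\calV$, and we use it as the palette in $\calT$. Outside $\calT$ we use $\calI$ and a spare color, glued along $\del\calT\setminus P$ as in Lemma~\ref{lem:colorable}. This makes $\phi_a$ a colored map $\Phi_a$. In $B_1(p)$ the palette is dilation invariant and independent of $\rho$, and it gives a coloring $\Phi_p$ of $\vphi_p$.

By \eqref{eq:Meps}, $\Phi_a$ has defect at most $|\Delta\phi_a|+C_\rho\eps^2$. Let $v_a$ be the $F_\eps$-minimizer on $\Omega$ with the boundary values of $\Phi_a$. It depends continuously on $a$, by Corollary~\ref{cor:comp}(b). The Green's function of the operator in Corollary~\ref{cor:comp}(c) is at most $C|x-x'|^{2-n}$ \cite{LSW}. Apply \eqref{eq:potential} to \eqref{eq:defect} on dyadic ranges of $r$. For $\eps$ small in terms of $\rho$, or $\eps=0$, this gives
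\begin{equation}\label{eq:close}
d(v_a,\Phi_a)\leq C\eta\,(\rho^{1/2}\ell^3+s^{\mu/2})\qquad\text{on }\Omega.
\end{equation}

\emph{Step 4: the vertices.} In $B_1(p)$ we have $d(\Phi_a,\Phi_p)=|\phi_a-\vphi_p|$, and
\[
\phi_a-\vphi_p=\eta(1-\chi)\sum_la_{p,l}\Psi_l+O(\rho^{5/2}\ell).
\]
Also $X(\Phi_a)=\phi_a-\vphi_p$ outside $\{|\vphi_p|\leq C\eta\}$. Combining this with \eqref{eq:close}, we find that both
\[
\eta^{-1}\|d(v_a,\Phi_p)\|_{L^2(B_1(p))}-|a|\qquad\text{and}\qquad\Big\|\eta^{-1}X(v_a)-\sum_la_{p,l}\Psi_l\Big\|_{L^2(B_1(p))}
\]
are at most $Cs^{\mu/2}+o(1)$ as $\rho\to0$, uniformly in $a$. Take $b=\min\{b_0,1/4\}$, which does not depend on the palette. Then take $s$, and then $\rho$, small. Proposition~\ref{prop:shoot} gives $a$ such that $v=v_a$ satisfies
\begin{equation}\label{eq:vertex}
d(v,\Phi_p)\leq C_s\eta|x-p|^{\nu_p+\delta}\qquad\text{on }B_{1/2}(p),\text{ for all }p\in\calV.
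\end{equation}

\emph{Step 5: the branching set.} For $y\in\Sigma\setminus\calV$, let $\sigma(y)=|c(y)|t(y)^{3/2}$ be the size of $\phi_0$ across the tube. It is comparable to $s^{3/2}|y-p|^{\nu_p}$ in $B_1(p)$, and is at least a constant times $\rho^{3/2}$ elsewhere. By \eqref{eq:close} and \eqref{eq:vertex},
\[
d(v,\Phi_a)=o(\sigma(y))\qquad\text{on }B_{3t(y)/2}(y),
\]
uniformly in $y$ as $\rho\to0$. On the same ball, $\phi_0$ differs from a rigid copy of $|c(y)|\re z^{3/2}$ by at most $Cs\,\sigma(y)$.

So, for small parameters, Proposition~\ref{prop:triple} applies after rescaling on $B_{t(y)/2}(y)\subset\calT$. It shows that in $\{|z|\leq t/32\}$ the branching set is a $\calC^1$ normal graph over $\Sigma\setminus\calV$. In case (a) its $\calC^1$ norm tends to zero with $\rho$.

Next consider a point of $\overline\calT$ with $|z|\geq t/32$, and a ball about it whose radius is a small fixed multiple of $t$. If the ball is far from the wall, as it is near $P$, then $|\phi_0|>d(v,\Phi_a)$ there and $v$ has the color of $\Phi_a$. Otherwise Lemma~\ref{lem:flat} applies, and only the two colors adjacent to the wall occur near the point. Thus there are no further branch points in $\overline\calT\setminus\calV$, and the spare color does not occur near $\del\calT\setminus\calV$.

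Setting $v=0$ wherever it has the spare color outside $\calT$ therefore gives a $W^{1,2}$ map with the same boundary values and no more energy. By uniqueness, the spare color never occurs outside $\calT$. So $v$ is a smooth section of $\calI$ there, by Lemma~\ref{lem:super}, and has no branch points outside $\calT$.

Regularity across $P$ and at the vertices follows as in the proof of Theorem~\ref{thm:tangent}. The same estimates bound $|\nabla v|$ on $\overline B$ independently of $\eps$. So $u=\pm\eps|v|$ is minimal on $B$ for small $\eps>0$, and $\pm|v|$ is harmonic if $\eps=0$. In both cases the branching set is the union of $\calV$ and a normal graph over $\Sigma\setminus\calV$ contained in $\{|z|\leq t/32\}$. Sliding within the normal discs of $\calT$ gives an ambient isotopy from $\Sigma$ to this set. It is continuous at the vertices because $t\to0$ there, and it moves points by less than $s$. \qed

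\begin{thebibliography}{CHSa26}

\bibitem[CHS84]{CHS} L. Caffarelli, R. Hardt and L. Simon, \emph{Minimal surfaces with isolated singularities}, Manuscripta Math. 48 (1984).

\bibitem[CKL09]{CKL} L. Caffarelli, A. Karakhanyan and F.-H. Lin, \emph{The geometry of solutions to a segregation problem for nondivergence systems}, J. Fixed Point Theory Appl. 5 (2009).

\bibitem[CL08]{CL} L. Caffarelli and F.-H. Lin, \emph{Singularly perturbed elliptic systems and multi-valued harmonic functions with free boundaries}, J. Amer. Math. Soc. 21 (2008).

\bibitem[CH24]{CH24} J. Chen and S. He, \emph{On the existence and rigidity of critical $\mathbb Z_2$ eigenvalues}, arXiv:2404.05387.

\bibitem[CH26]{CH26} J. Chen and S. He, \emph{Examples of $\mathbb Z/2$-harmonic $1$-forms}, arXiv:2609.18915.

\bibitem[CHSa26]{CHSa} J. Chen, S. He and W. A. Salm, \emph{Prescribed singular sets for $\mathbb Z/2$-harmonic $1$-forms on $\R^n$}, arXiv:2609.13059.

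\bibitem[CTV05]{CTV} M. Conti, S. Terracini and G. Verzini, \emph{A variational problem for the spatial segregation of reaction-diffusion systems}, Indiana Univ. Math. J. 54 (2005).

\bibitem[EP13]{EP} A. Enciso and D. Peralta-Salas, \emph{Submanifolds that are level sets of solutions to a second-order elliptic PDE}, Adv. Math. 249 (2013).

\bibitem[FoS18]{FoS} M. Focardi and E. Spadaro, \emph{How a minimal surface leaves a thin obstacle}, arXiv:1804.02890.

\bibitem[FMM26]{FMM} F. Franceschini, R. Mazzeo and P. Minter, \emph{Minimal surfaces with stratified branching sets}, arXiv:2603.27168.

\bibitem[FS25]{FS25} F. Franceschini and O. Savin, \emph{Solutions to the thin obstacle problem with non-2D frequency}, arXiv:2504.16486.

\bibitem[GT01]{GT} D. Gilbarg and N. Trudinger, \emph{Elliptic partial differential equations of second order}, Springer, 2001.

\bibitem[Giu03]{Giu} E. Giusti, \emph{Direct methods in the calculus of variations}, World Scientific, 2003.

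\bibitem[GS92]{GS} M. Gromov and R. Schoen, \emph{Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one}, Publ. Math. IH\'ES 76 (1992).

\bibitem[Hie20]{Hie} F. Hiesmayr, \emph{A Bernstein theorem for two-valued minimal graphs in dimension four}, arXiv:2011.13792.

\bibitem[JS68]{JS} H. Jenkins and J. Serrin, \emph{The Dirichlet problem for the minimal surface equation in higher dimensions}, J. Reine Angew. Math. 229 (1968).

\bibitem[Kor86]{Kor} N. Korevaar, \emph{An easy proof of the interior gradient bound for solutions to the prescribed mean curvature equation}, Proc. Sympos. Pure Math. 45 (1986).

\bibitem[Kru19]{Kru19} B. Krummel, \emph{Existence and regularity of multivalued solutions to elliptic equations and systems}, Comm. Anal. Geom. 27 (2019).

\bibitem[KW13]{KW13} B. Krummel and N. Wickramasekera, \emph{Fine properties of branch point singularities: two-valued harmonic functions}, arXiv:1311.0923.

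\bibitem[KW21]{KW21} B. Krummel and N. Wickramasekera, \emph{Fine properties of branch point singularities: stationary two-valued graphs and stable minimal hypersurfaces near points of density $<3$}, arXiv:2111.12246.

\bibitem[LSW63]{LSW} W. Littman, G. Stampacchia and H. Weinberger, \emph{Regular points for elliptic equations with discontinuous coefficients}, Ann. Scuola Norm. Sup. Pisa 17 (1963).

\bibitem[Nar68]{Nar} R. Narasimhan, \emph{Analysis on real and complex manifolds}, North-Holland, 1968.

\bibitem[OV24]{OV} R. Ognibene and B. Velichkov, \emph{Structure of the free interfaces near triple junction singularities in harmonic maps and optimal partition problems}, arXiv:2412.00781.

\bibitem[SW07]{SW07} L. Simon and N. Wickramasekera, \emph{Stable branched minimal immersions with prescribed boundary}, J. Differential Geom. 75 (2007).

\bibitem[SW16]{SW16} L. Simon and N. Wickramasekera, \emph{A frequency function and singular set bounds for branched minimal immersions}, Comm. Pure Appl. Math. 69 (2016).

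\bibitem[TW20]{TW20} C. H. Taubes and Y. Wu, \emph{Examples of singularity models for $\mathbb Z/2$ harmonic $1$-forms and spinors in dimension $3$}, arXiv:2001.00227.

\end{thebibliography}

\end{document}
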